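\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Fac}{\operatorname{Fac}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Linear witnesses in torsion-free hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that torsion-free hyperbolic groups are elementarily bounded: if a first-order formula has a witness, it has one whose length is at most linear in that of the parameters. This was known for positive formulas. Equivalently, the subgroups of an ultrapower defined by growth conditions are elementary. The proof applies to every torsion-free group acting acylindrically on a hyperbolic Cayley graph.
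\end{abstract}

\section{Introduction}

Two conjugate elements of a hyperbolic group are conjugate by an element whose length is at most linear in theirs. Solutions of quadratic equations in free groups obey a similar bound \cite{KV}. One can ask whether such a bound holds for every first-order condition. Following Debruille \cite{Deb}, call a finitely generated group $G$ \emph{elementarily bounded} if for every formula $\psi(\mathbf x,\mathbf y)$ there is a constant $C$ such that, for all tuples $\mathbf p$ in $G$,
\begin{equation}\label{Bound}
G\models\exists\mathbf y\,\psi(\mathbf p,\mathbf y)
\ \Longrightarrow\
G\models\psi(\mathbf p,\mathbf q)\text{ for some $\mathbf q$ with }|\mathbf q|\le C(1+|\mathbf p|).
\end{equation}
The length of a tuple is the largest word length of its entries.

The question has a second form. In an ultrapower of $G$, the sequences whose lengths satisfy a growth condition, such as $|g_n|=O(n)$, form a subgroup called a hull (see Section~\ref{HullSec}). These subgroups go back to Ould Houcine. Debruille shows that $G$ is elementarily bounded if and only if all its hulls are elementary subgroups of the ultrapower, and asks for which groups this happens. Her main result deals with formulas without negations.

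\begin{thm}\cite[Theorem 1.4]{Deb}\label{Positive}
If $G$ is torsion-free hyperbolic, a positive formula with parameters in a hull holds in that hull if and only if it holds in the ultrapower.
\end{thm}

This leaves the general case open, even for free groups. We settle it.

\begin{thm}\label{Main}
Every torsion-free hyperbolic group is elementarily bounded.
\end{thm}

The generating set need not be finite. Recall that an action on a metric space is acylindrical if for every $\epsilon$ there are $R$ and $k$ such that at most $k$ elements move by at most $\epsilon$ each of two given points at distance at least $R$. Theorem~\ref{Main} is a special case of

\begin{thm}\label{General}
Let $G$ be a torsion-free group with a generating set $X$, possibly infinite. Suppose that the Cayley graph of $(G,X)$ is hyperbolic and that $G$ acts on it acylindrically. Measure lengths with respect to $X$. Then every hull is an elementary subgroup of the ultrapower, and every formula satisfies \eqref{Bound} for some $C$.
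\end{thm}

This covers free products of torsion-free groups with the syllable length, and torsion-free relatively hyperbolic groups with the relative length \cite[Proposition 5.2]{Osi}. The choice of $X$ matters: some finitely generated acylindrically hyperbolic groups are not elementarily bounded for their usual word length \cite{Deb}.

Applying Theorem~\ref{Main} to each quantifier of a formula gives

\begin{cor}\label{Complexity}
Let $G$ be torsion-free hyperbolic. Membership in any fixed definable subset of $G^n$ can be decided in deterministic linear space, and lies in the polynomial hierarchy. Every definable function $f:G^n\to G$ satisfies $|f(\mathbf p)|=O(1+|\mathbf p|)$.
\end{cor}

We do not use the quantifier elimination of Sela \cite{Sel} and of Kharlampovich and Myasnikov \cite{KM}. Our constants are not effective, and we do not treat groups with torsion.

Here is the idea of the proof for $G=\Z$. If \eqref{Bound} fails, the ultrapower contains parameters $\mathbf p$ whose shortest witness $y$ is infinitely longer than $\mathbf p$. Let $B$ be the hull of elements of length $O(|y|)$, and $N$ the hull of elements of length $o(|y|)$. Then $B$ is the direct sum of $N$ and a rational vector space. Halving the second summand is an automorphism of $B$ which fixes $\mathbf p$ and shortens $y$. By induction on formulas, $B$ and the ultrapower agree on what a witness is, so we have a contradiction.

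In general $B$ acts on a real tree, with point stabilizer $N$. The shortening argument of Rips and Sela \cite{RS}, which underlies Theorem~\ref{Positive}, shortens $y$ by an automorphism of a finitely generated subgroup of $B$. Such a map preserves equations, but there is no evident reason for it to preserve a formula with alternating quantifiers. We work instead with convex subgroups of $B$, which contain every ``subword'' of each of their elements. We show that suitable bi-Lipschitz isomorphisms between convex subgroups form a back-and-forth system, so that they preserve all formulas. We then find one which shortens $y$. Rips theory leaves three cases for this, according to whether $y$ involves a periodic line, a surface, or neither.

Section~\ref{HullSec} defines hulls. Section~\ref{ConeSec} introduces convex subgroups, and Section~\ref{TreeSec} states the known results on real trees that we need. In Section~\ref{MainSec} we prove the results above, assuming an extension result (Proposition~\ref{Extension}) and a contraction result (Proposition~\ref{Contraction}). Both rely on a compactness argument given in Section~\ref{RealSec}. They are proved in the last two sections.

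\section{Hulls}\label{HullSec}

From now on $G$ and $X$ are as in Theorem~\ref{General}. Fix a non principal ultrafilter $\U$ on $\N$ and let $M=G^\U$. This group is torsion-free, and word length extends to a map $|\cdot|:M\to\N^\U$.

\begin{defi}\emph{(hull)}
Let $\Lambda$ be an initial segment of $\N^\U$ which contains $1$ and is closed under addition. The subgroup $\{g\in M:|g|\in\Lambda\}$ is called a hull.
\end{defi}

A subset of $M^k$ is \emph{internal} if it is an ultraproduct of subsets of $G^k$. Definable sets are internal by \L o\'s's theorem. A non empty internal subset of $M$ has an element of minimal length. We will often use \emph{saturation}: a countable system of internal conditions, in countably many unknowns, has a solution in $M$ provided each finite subsystem has one.

\section{Some preliminary results on the asymptotic cone}\label{ConeSec}

We may assume that the Cayley graph is unbounded, since otherwise Theorem~\ref{General} is trivial. Fix an infinite $\lambda\in\N^\U$. Let $B$ be the hull of those $g$ for which $|g|/\lambda$ is finite, and let $\|g\|$ be the standard part of this ratio. Let $N=\{g:\|g\|=0\}$.

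The set $T=B/N$, with $d(gN,hN)=\|g^{-1}h\|$, is an asymptotic cone of a hyperbolic space, hence a real tree. The group $B$ acts transitively on $T$, and $N$ is the stabilizer of a base point $o$. We write $I_g=[o,go]$. An \emph{arc} is a segment which is not a point. Two subtrees \emph{overlap} if they share an arc.

A condition such as $\|x\|=r$ is a countable conjunction of internal conditions. To apply saturation to it, we only need to satisfy it up to an arbitrarily small error.

\subsection{Periodic lines}

Let $\delta$ be a hyperbolicity constant. A loxodromic element $g$ of $G$ has a stable translation length $\tau(g)>0$. It also has an axis, by which we mean a uniform quasi-geodesic between its two fixed points at infinity. The stabilizer $E(g)$ of this pair of points is virtually cyclic \cite[Lemma 6.5]{DGO}, hence infinite cyclic. There is a constant $C_0$ with the following two standard properties.
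\begin{itemize}
\item[(i)] Suppose $g\ne1$ moves by at most $m$ both ends of a geodesic of length at least $3C_0(m+1)$. Then $g$ is loxodromic, and the geodesic follows its axis except within $C_0(m+1)$ of the ends.
\item[(ii)] If the axes of $g$ and $h$ fellow travel for a length $C_0(\tau(g)+\tau(h)+1)$, then $E(g)=E(h)$.
\end{itemize}
Indeed, by acylindricity fewer than some fixed number $k$ of elements move two distant points by $O(\delta)$. In (i), the distinct elements $g,\dots,g^k$ shift the middle of the geodesic along itself, up to an error $O(\delta)$. So one of these shifts is large compared to $\delta$, and the corresponding power is loxodromic with the required axis. In (ii), two of the commutators $[g^i,h]$, $1\le i\le k$, are equal, so $h$ commutes with a power of $g$.

We extend these notions to $M$ coordinate by coordinate.

\begin{defi}\emph{(periodic line)}
Let $c\in B$ be loxodromic, with $\tau(c)/\lambda$ infinitesimal. The limit $\ell\subset T$ of its axis is called a periodic line, and we set $A_\ell=E(c)\cap B$. An arc is periodic if it lies in a periodic line.
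\end{defi}

\begin{lemma}\label{Lines}
\begin{enumerate}
\item The abelian group $A_\ell$ acts transitively on $\ell$ by translations, with non trivial kernel. Overlapping periodic lines are equal. If $g\ell$ overlaps $\ell$, then $g\in A_\ell$.
\item If an arc $J$ is not periodic, there is $\eta>0$ such that no non trivial element of $B$ moves both ends of $J$ by less than $\eta$. Thus no non trivial element preserves $J$, and only finitely many elements send $J$ into a given segment.
\item If $s\in B$ is hyperbolic in $T$, it has at most one $k$-th root in $M$. Such a root lies in $B$ and has the same axis in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from (ii) and from the fact that $E(c)$ is its own normalizer. The third holds because a root of $s$ lies in $E(s)\simeq\Z^\U$.

For the second, suppose that for every $\eta$ some $g_\eta\neq1$ moves both ends of $J$ by less than $\eta$. For small $\eta$, by (i) and (ii), the $g_\eta$ are loxodromic and lie in a single group $E(c)=\{c^m:m\in\Z^\U\}$. The ratio $\tau(c)/\lambda$ is infinitesimal, and the limit of the axis of $c$ contains $J$. So $J$ is periodic. The remaining claims follow, as $B$ is torsion-free and segments are compact.
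\end{proof}

In particular, an arc is periodic if and only if a non trivial element fixes it pointwise.

\subsection{Convex subgroups}

For a subtree $Y$ of $T$, set
$$\wt Y=\{a\in B: ao\in Y\},\qquad \Fac(Y)=\{a^{-1}b:a,b\in\wt Y\}.$$
We say that $a$ lies over $ao$. The elements of $\Fac(I_g)$ are the \emph{factors} of $g$; they include all elements of $N$. A product $g_1\cdots g_k$ is \emph{reduced} if its norm is $\sum\|g_i\|$.

\begin{defi}\emph{(convex subgroup)}
A subgroup $H$ of $B$ is convex if it contains all factors of its elements. The sets $gHo$ are then subtrees which partition $T$. We call them $H$-blocks. The span of a subset of $B$ is the smallest convex subgroup containing it.
\end{defi}

Suppose that a non empty set $P$ contains all factors of its elements. For $g\in\langle P\rangle$, the segment $I_g$ is covered by finitely many translates of segments $I_p$ with $p\in P$. Hence $\langle P\rangle$ is convex, and each of its elements is a reduced product of elements of $P$.

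\begin{defi}\emph{(orthogonal, dense subgroup)}
For $H$ convex, $H^\perp$ is the set of $g\in B$ such that $I_g$ overlaps no $H$-block. We say that $H$ is dense in a convex subgroup $K\geq H$ if $K\cap H^\perp=N$.
\end{defi}

The set $H^\perp$ is a convex subgroup, $H\cap H^\perp=N$, and $\langle H_1,H_2\rangle^\perp=H_1^\perp\cap H_2^\perp$. If $H$ is dense in $K$ then $K^\perp=H^\perp$.

\begin{lemma}\label{Local}
Let $P$ be as above. Let $\chi:P\to B$ satisfy $\chi(a^{-1}b)\chi(b^{-1}c)=\chi(a^{-1}c)$ whenever $a,b,c\in\wt I_p$ for some $p\in P$. Then $\chi$ extends to a morphism $\langle P\rangle\to B$.
\end{lemma}

\begin{proof}
Given $g\in\langle P\rangle$, choose $1=a_0,\dots,a_k=g$ lying over $I_g$ in this order, with $a_{i-1}^{-1}a_i\in P$. Set $\chi(g)=\prod\chi(a_{i-1}^{-1}a_i)$. Inserting a term in the sequence does not change the product, and any two sequences have a common refinement. So $\chi$ is well defined, and it respects inverses and reduced products. Given $g$ and $h$, take $m$ over the centre of the tripod with ends $o,go,gho$. The products $g=m(m^{-1}g)$, $h=(g^{-1}m)(m^{-1}gh)$ and $gh=m(m^{-1}gh)$ are reduced, so $\chi(gh)=\chi(g)\chi(h)$.
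\end{proof}

\begin{defi}\emph{(geometric isomorphism)}
An isomorphism $\phi:H\to H'$ between convex subgroups is geometric if it fixes $N$ pointwise and there is $\kappa$ such that $\kappa^{-1}\|h\|\le\|\phi(h)\|\le\kappa\|h\|$ for all $h$.
\end{defi}

Such a map induces an equivariant homeomorphism $Ho\to H'o$. It therefore preserves factors, reduced products and periodic arcs.

\begin{lemma}\label{Build}
\begin{enumerate}
\item Let $\phi_i:H_i\to H_i'$, $i=1,2$, be geometric, with $H_1\cap H_2=H_1'\cap H_2'=N$. They extend to a geometric isomorphism $\langle H_1,H_2\rangle\to\langle H_1',H_2'\rangle$.
\item Let $f:Y\to Y'$ be a bi-Lipschitz bijection between subtrees. Let $F:\wt Y\to\wt{Y'}$ satisfy $F(a)o=f(ao)$ and $F(an)=F(a)n$ for $n\in N$. Suppose that
\begin{equation}\label{Chart}
a^{-1}b=a'^{-1}b'\iff F(a)^{-1}F(b)=F(a')^{-1}F(b').
\end{equation}
Then $a^{-1}b\mapsto F(a)^{-1}F(b)$ extends to a geometric isomorphism $\langle\Fac(Y)\rangle\to\langle\Fac(Y')\rangle$.
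\end{enumerate}
\end{lemma}

\begin{proof}
In each case we have a bijection between generating sets which fixes $N$ and distorts norms by a bounded factor. Lemma~\ref{Local} applies to this bijection and to its inverse. The two extensions are mutually inverse. They are Lipschitz because every element is a reduced product of generators.
\end{proof}

Say that a subgroup $S$ of $B$ is \emph{full} on a subtree $Y$ if it preserves $Y$ and contains every $g$ such that $gY$ overlaps $Y$.

\begin{lemma}\label{Full}
Let $S,S'$ be full on $Y,Y'$. Let $\theta:S\to S'$ be an isomorphism, and $f:Y\to Y'$ a $\theta$-equivariant bijection which multiplies distances by $r$. Suppose that for each $x\in Y$ there is $c_x\in B$ such that $c_xx=f(x)$, and $\theta(s)=c_xsc_x^{-1}$ for all $s\in S$ fixing $x$. Then there is a geometric isomorphism $\langle\Fac(Y)\rangle\to\langle\Fac(Y')\rangle$ which multiplies norms by $r$.
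\end{lemma}

\begin{proof}
Choose representatives $a$ of the double cosets $SaN$ in $\wt Y$, and set $F(san)=\theta(s)c_{ao}an$. This is a well defined equivariant bijection over $f$. If $ao\ne bo$, by fullness each side of \eqref{Chart} says that $(a',b')=(sa,sb)$ for some $s\in S$. If $ao=bo$, then \eqref{Chart} is clear. Apply Lemma~\ref{Build}.
\end{proof}

\subsection{Elements without overlaps}

\begin{lemma}\label{Fresh}
Suppose $G$ is not cyclic. Let $H$ be a countably spanned convex subgroup, and let $r>0$. There is $z\in H^\perp$ with $\|z\|=r$ such that $gI_z$ overlaps $I_z$ only for $g=1$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{Osi}, $G$ has two independent loxodromic elements. They give distinct periodic lines $\ell,\ell'$ through $o$. Let $h_1,h_2,\dots$ span $H$, and fix $\epsilon>0$. Let $z_\epsilon=a_1\cdots a_k$, where the $a_i$ lie alternately in $A_\ell$ and $A_{\ell'}$. Choose their norms positive, pairwise distinct, smaller than $\epsilon/4$, and with sum $r$. Choose them also outside the countable set of lengths of maximal periodic arcs of the segments $I_{h_j}$.

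This product is reduced, and the maximal periodic arcs of $I_{z_\epsilon}$ are the $k$ obvious ones. An overlap of length $\epsilon$ contains one of them in its interior. By our choice of lengths, $I_{z_\epsilon}$ has no such overlap with a translate of an $I_{h_j}$. If it has one with $gI_{z_\epsilon}$, then $g$ preserves that periodic arc. Thus $g$ fixes this arc, and hence a larger arc, which is not periodic. So $g=1$.

Consider the internal conditions saying that the geodesic $[1,z]$ does not fellow travel for a length $\epsilon\lambda$ with any $M$-translate of $[1,h_j]$, nor with any non trivial $M$-translate of itself. For $z\in B$, a translation violating them lies in $B$. So $z_\epsilon$ satisfies them. By saturation, some $z$ of norm $r$ satisfies them for all $j$ and all rational $\epsilon>0$.
\end{proof}

\section{Actions on real trees}\label{TreeSec}

We collect here the four main external results used below. A \emph{system of isometries} is a finite disjoint union of compact intervals, together with finitely many isometries between closed subintervals. These isometries and their inverses are the generators. The first result is Imanishi's theorem.

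\begin{thm}\cite[Theorem 3.1]{GLP}\label{Imanishi}
One can remove finitely many points from a system of isometries so that each remaining interval $J$ is open and of one of two types.
\begin{itemize}
\item Finite type: a generator defined at a point of $J$ is defined on all of $J$, and maps it onto an interval of finite type.
\item Minimal type: for every $x\in J$ and every open subinterval $J_0$ of $J$, some composition of generators sends a neighbourhood of $x$ into $J_0$.
\end{itemize}
\end{thm}

\begin{defi}\emph{(subgroup of surface type)}
A subgroup $S$ of $B$ is of surface type if it is the fundamental group of a compact surface of negative Euler characteristic, and preserves a subtree $Y_S$ of $T$ which is equivariantly isometric to the tree dual to an arational measured foliation on this surface.
\end{defi}

The surface may be closed or non orientable. The tree $Y_S$ is the minimal $S$-invariant subtree, and is not a line. Its non trivial point stabilizers in $S$ are the boundary subgroups, each of which fixes a single point of $Y_S$. The action is \emph{indecomposable} \cite[Proposition 1.25]{Gui}: given an arc $I$ of $Y_S$, any arc of $Y_S$ is covered by a finite chain of $S$-translates of $I$, each overlapping the next. By Lemma~\ref{Lines}, it follows that $Y_S$ contains no periodic arc.

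\begin{thm}\cite[Theorem 5.1]{Gui}\label{Rips}
Let $L\le B$ be finitely generated and act minimally, without a global fixed point, on a subtree $Y$ containing no periodic arc. Suppose $L$ is freely indecomposable relative to a finite family of elliptic subgroups. Then $Y$ is covered by an $L$-invariant family of subtrees, no two of which overlap, such that each arc is covered by finitely many of them. Each of these subtrees is of the form $Y_S$, where $S$ is its stabilizer in $L$ and is of surface type.
\end{thm}

To obtain this form of Guirardel's theorem, note that arc stabilizers are trivial. The theorem then decomposes $Y$ into simplicial, axial and Seifert type pieces. A simplicial edge would give a relative free splitting. An axial piece would be periodic by Lemma~\ref{Lines}. The Seifert type pieces come from surfaces because $B$ is torsion-free.

\begin{thm}\cite[Theorem 5.3]{Hor}\label{Horbez}
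Let $L=L_1*\dots*L_k*\mathbb F$ be finitely generated, with $\mathbb F$ free. Suppose $L$ acts minimally and non trivially on a real tree $Y$, with trivial arc stabilizers and with each $L_i$ elliptic. Then there are metric simplicial $L$-trees $Y_j$, with trivial edge stabilizers and with each $L_i$ elliptic, which admit $1$-Lipschitz equivariant maps to $Y$, and whose translation length functions converge pointwise to that of $Y$.
\end{thm}

\begin{thm}\cite{LM,Ham,EGPS}\label{Orbit}
Let $S$ be of surface type, and let $l$ be its translation length function on $Y_S$. For every $r>0$ there are automorphisms $\sigma_j$ of $S$, each restricting to a conjugation on every boundary subgroup, such that $l\circ\sigma_j\to rl$ pointwise.
\end{thm}

Indeed, consider a filling measured lamination without closed leaves. The closure of its mapping class group orbit contains every measured lamination without one-sided closed leaves, and in particular all its multiples. This is due to Lindenstrauss and Mirzakhani and to Hamenst\"adt for orientable surfaces, and is \cite[Theorem 1.1]{EGPS} in general. The surfaces excluded there carry no arational foliation.

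To get the boundary condition, let $\Gamma_0$ be the subgroup of mapping classes which preserve each boundary component with its orientation. It is normal, of some finite index $k$. Let $\mathcal O$ be the closure of $\Gamma_0l$. Then $r^{1/k}l\in\gamma\mathcal O$ for some mapping class $\gamma$. Hence $r^{1/k}\mathcal O\subset\gamma\mathcal O$, and $r\mathcal O\subset\gamma^k\mathcal O=\mathcal O$.

\section{Shortening witnesses}\label{MainSec}

\subsection{Two propositions}

The proofs of the next two statements take up Sections~\ref{RealSec} to~\ref{ContrSec}.

\begin{prop}\label{Extension}
Suppose $G$ is not cyclic. Let $\phi:H\to H'$ be a geometric isomorphism between countably spanned convex subgroups, with $H^\perp=H'^\perp$. Let $y\in B$. Then $\phi$ extends to a geometric isomorphism $\hat\phi:K\to K'$ between countably spanned convex subgroups, with $K^\perp=K'^\perp$ and $y\in K$.

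Suppose moreover that $\|\phi(h)\|\le\|h\|$ for all factors $h$ of $y$ lying in $H$, with strict inequality for one of them. Then we can ensure that $\|\hat\phi(y)\|<\|y\|$.
\end{prop}

\begin{prop}\label{Contraction}
Suppose $G$ is not cyclic, and let $y\in B\setminus N$. There are a countably spanned convex subgroup $H$ and a geometric automorphism $\phi$ of $H$ such that $\|\phi(h)\|\le\|h\|$ for all factors $h$ of $y$ lying in $H$, with strict inequality for one of them.
\end{prop}

Together they give a shortening argument which preserves all formulas.

\begin{thm}\label{Shortening}
For every $y\in B\setminus N$ there is $y'\in B$ with $\|y'\|<\|y\|$, such that $y$ and $y'$ satisfy in $B$ the same formulas with parameters in $N$.
\end{thm}

\begin{proof}
If $G$ is cyclic, $T$ is a periodic line, and Lemma~\ref{LineCase} below gives an automorphism of $B$ which fixes $N$ and halves norms.

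Otherwise, consider the family of geometric isomorphisms $H\to H'$ between countably spanned convex subgroups with $H^\perp=H'^\perp$. It is closed under taking inverses. By Proposition~\ref{Extension} it is a back-and-forth system of partial isomorphisms of $B$, so its members preserve all formulas. Start with the automorphism $\phi$ of Proposition~\ref{Contraction}, extend it by Proposition~\ref{Extension}, and take $y'=\hat\phi(y)$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{General}]
We show by induction on formulas, for all hulls at once, that a formula with parameters in a hull has the same truth value in that hull and in $M$. Atomic formulas and Boolean connectives are immediate. Suppose the claim holds for $\psi(\mathbf x,y)$. Let $\mathbf p$ lie in a hull $Q$, and suppose $M\models\exists y\,\psi(\mathbf p,y)$. It is enough to find such a witness in $Q$.

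Choose a witness $y\in M$ of minimal length, and suppose that $y\notin Q$. Then $\lambda=|y|$ exceeds $k(1+|\mathbf p|)$ for all $k\in\N$. Define $B$ and $N$ using this $\lambda$, so that $\mathbf p$ lies in $N$ and $\|y\|=1$. By the induction hypothesis for the hull $B$, we have $B\models\psi(\mathbf p,y)$. Theorem~\ref{Shortening} gives $y'$ with $\|y'\|<1$ and $B\models\psi(\mathbf p,y')$. By the induction hypothesis again, $M\models\psi(\mathbf p,y')$. This contradicts minimality. So all hulls are elementary.

Suppose now that \eqref{Bound} fails for a formula $\psi$ and every $C$. For each $n$ choose $\mathbf p_n$ which has a witness, but none of length at most $n(1+|\mathbf p_n|)$. Let $\mathbf p=(\mathbf p_n)$. The elements of length at most a standard multiple of $1+|\mathbf p|$ form a hull. This hull contains $\mathbf p$ and no witness for $\mathbf p$ in the sense of $M$, which is a contradiction.
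\end{proof}

\begin{proof}[Proof of Corollary~\ref{Complexity}]
The bound on functions is a special case of \eqref{Bound}. For the first assertion, apply \eqref{Bound} to the subformulas of a defining formula and to their negations. This shows that all quantifiers can be restricted to words of length linear in that of the input. The word problem of $G$ is solvable in linear time, so the result follows.
\end{proof}

\section{A realization result}\label{RealSec}

In this section and the next, $G$ is not cyclic. Let $d_\mu$ be a $B$-invariant metric on $T$ which is additive along segments and satisfies $\kappa^{-1}d\le d_\mu\le\kappa d$. Then $(T,d_\mu)$ is a real tree with the same segments as $T$. Write $\mu(g)=d_\mu(o,go)$. We give a condition under which a convex subgroup has a copy whose norm is $\mu$.

\begin{defi}\emph{(almost free)}
Let $H\le K$ be convex. We say that $K$ is almost free over $H$ (for $\mu$) if the following holds. For every finite $D\subset K$ and every $\epsilon>0$, there are a morphism $\pi:H*\mathbb F(t_1,\dots,t_k)\to K$ which is the identity on $H$, and preimages $w_g$ of the elements $g\in D$, such that:
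\begin{itemize}
\item $w_g=g$ if $g\in H$, and $w_gw_h=w_{gh}$ if $g,h,gh\in D$;
\item $w_g$ is a product of elements $x_j\in H\cup\{t_i^{\pm1}\}$ with $\sum\mu(\pi(x_j))\le\mu(g)+\epsilon$.
\end{itemize}
\end{defi}

\begin{prop}\label{Real}
Let $H\le K$ be countably spanned convex subgroups. Let $\phi:H\to H'$ be geometric, with $\|\phi(h)\|=\mu(h)$ for all $h\in H$. Suppose that $K$ is almost free over $H$, and that every periodic arc of $Ko$ lies in an $H$-block.

Then $\phi$ extends to a geometric isomorphism $\hat\phi:K\to K'$ with $\|\hat\phi(g)\|=\mu(g)$ for all $g\in K$. If $H=N$, we can also require $K\cap K'=N$.
\end{prop}

The difficulty is to prevent new overlaps from appearing in the image. We control them with the pseudo-metric
$$\Delta(g,h)=\inf\{\max(\|s\|,\|t\|):h=sgt\}.$$
It measures how close the ends of a translate of $I_g$ can come to those of $I_h$. It is the standard part of an internal function, so lower bounds on $\Delta$ can be imposed by saturation.

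\begin{proof}
\textbf{1. A countable subgroup.}
We choose a countable subgroup $L\le K$ such that the $L$-invariant tree $Y=\bigcup_{g\in L}I_g$ has the following properties.
\begin{itemize}
\item[(a)] $L$ spans $K$, and $Lo$ is dense in every arc of $Y$.
\item[(b)] Every $H$-block which overlaps $Y$ meets $Lo$.
\item[(c)] If a point of $Y$ has non trivial stabilizer in $L$, its $H$-block meets $Lo$.
\item[(d)] Every element of $B$ which sends a non periodic arc of $Y$ into $Y$ lies in $L$.
\end{itemize}
For a given countable subgroup, each requirement is met by adding countably many elements of $K$. This is clear for (a) and (b). For (c), the fixed set in $Y$ of a non trivial element is at most a point or lies in a periodic line, so it lies in one $H$-block. For (d), there is a countable family of non periodic arcs of $Y$ such that every non periodic arc of $Y$ contains one of them. There is also a countable family of segments of $Y$ such that every arc of $Y$ lies in one of them. Lemma~\ref{Lines} then leaves countably many elements, and these lie in $K$ since they preserve the $K$-block $Ko$. We obtain $L$ by repeating these additions countably many times.

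\medskip\noindent\textbf{2. A morphism on $L$.}
We claim that there is a morphism $\theta:L\to B$ which agrees with $\phi$ on $L\cap H$, and satisfies for all $g,h\in L$
\begin{align}
\|\theta(g)\|&=\mu(g),\label{T1}\\
\Delta(\theta(g),\theta(h))&\ge\min\big(\kappa^{-1}\Delta(g,h),\ \mu(g)/3\big),\label{T2}\\
\Delta(\theta(g),h)&\ge\mu(g)/3\qquad\text{if }H=N.\label{T3}
\end{align}
By saturation it is enough to satisfy these conditions on a finite set $D\subset L$, with an error $\epsilon$ in \eqref{T1}.

Take $\pi$ and the $w_g$ given by almost freeness, and let $e_i=\pi(t_i)$. If $e_i\in N$ we substitute $e_i$ for $t_i$, so we may assume $\mu(e_i)>0$. Use Lemma~\ref{Fresh} to choose successively elements $z_i$ of norm $\mu(e_i)$, without self-overlaps, in the orthogonal of the span of $H'$, $K$ and $z_1,\dots,z_{i-1}$. Let $R$ be the span of $H'$ and the $z_i$. For $g\in D$, let $\theta(g)\in R$ be the image of $w_g$ under the morphism which extends $\phi$ and sends $t_i$ to $z_i$. Then $\theta$ respects products in $D$, agrees with $\phi$ on $D\cap H$, and $\|\theta(g)\|\le\mu(g)+\epsilon$.

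We now build a morphism $\rho:R\to K$. On $H'$ it is $\phi^{-1}$. For each $i$, lift the isometry $(I_{z_i},d)\to(I_{e_i},d_\mu)$ to a right $N$-equivariant map $F_i:\wt I_{z_i}\to\wt I_{e_i}$ with $F_i(1)=1$ and $F_i(z_i)=e_i$. On the factors of $z_i$, set $\rho(a^{-1}b)=F_i(a)^{-1}F_i(b)$. This is well defined because $z_i$ has no self-overlaps. The domains of these maps meet pairwise in $N$, on which they are all the identity. By Lemma~\ref{Local} they extend to $R$. We have $\rho(\theta(g))=g$ for $g\in D$. Writing $x\in R$ as a reduced product of generators gives $\mu(\rho(x))\le\|x\|$. In particular $\|\theta(g)\|\ge\mu(g)$.

Suppose $\theta(h)=s\theta(g)t$ with $\|s\|,\|t\|<\mu(g)/3$. Then $sI_{\theta(g)}$ overlaps $I_{\theta(h)}$. As $R$ is convex, $s$ lies in $R$, and hence so does $t$. Thus $h=\rho(s)g\rho(t)$, so $\Delta(g,h)\le\kappa\max(\|s\|,\|t\|)$. This proves \eqref{T2}. If $H=N$ then $R\le K^\perp$, so no translate of $I_{\theta(g)}$ overlaps $I_h$. This proves \eqref{T3}, and the claim.

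By \eqref{T1}, the map $go\mapsto\theta(g)o$ extends to a $\theta$-equivariant isometry $f$ from $(Y,d_\mu)$ onto a subtree $Y'$ of $(T,d)$.

\medskip\noindent\textbf{3. A lift of $f$.}
We construct $F:\wt Y\to\wt{Y'}$ over $f$ such that
\begin{equation}\label{Equiv}
F(gah)=\theta(g)F(a)\phi(h)\qquad(g\in L,\ h\in H,\ a,ah\in\wt Y).
\end{equation}
We work in one double coset $LaH$ at a time. On $LH\cap\wt Y$, set $F(gh)=\theta(g)\phi(h)$. This is well defined since $\theta=\phi$ on $L\cap H$. If $h\in H\cap\wt Y$, then $(L\cap H)o$ is dense in $I_h$ by (a), so $\phi(h)o=f(ho)$ by continuity. Thus $F$ lies over $f$.

Let $a\in\wt Y$ represent another double coset. By (b) and (c), the block $aHo$ meets $Y$ only in $ao$, and this point has trivial stabilizer in $L$. So each element of $LaH\cap\wt Y$ can be written uniquely as $gan$ with $g\in L$ and $n\in N$. Choose any $F(a)$ over $f(ao)$, and set $F(gan)=\theta(g)F(a)n$.

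\medskip\noindent\textbf{4. There are no new overlaps.}
Let $J=[ao,bo]$ and $J'=[a'o,b'o]$ be oriented arcs of $Y$, with $J$ not periodic. Suppose that an element of $B$ sends $f(J)$ onto $f(J')$. We claim that an element of $L$ sends $J$ onto $J'$.

Approximate the four endpoints by points $a_no,b_no,a_n'o,b_n'o$ with $a_n,b_n,a_n',b_n'\in L$. Then
$$\Delta\big(\theta(a_n^{-1}b_n),\theta(a_n'^{-1}b_n')\big)\to0,$$
while $\mu(a_n^{-1}b_n)$ has a positive limit. By \eqref{T2} we get $\Delta(a^{-1}b,a'^{-1}b')=0$. So there are $g_n\in B$ with $g_nao\to a'o$ and $g_nbo\to b'o$. By Lemma~\ref{Lines} the sequence $(g_n)$ is eventually constant. Its value sends $J$ onto $J'$, and lies in $L$ by (d).

It follows that an arc $J$ of $Y$ is periodic if and only if $f(J)$ is. Indeed, if $J$ is periodic it lies in an $H$-block, and we use \eqref{Equiv} and the fact that $\phi$ preserves periodic arcs. Conversely, suppose that $f(J)$ is periodic and $J$ is not. Choose a non periodic proper subarc $J_0$ of $J$. The arc $f(J_0)$ has infinitely many translates in $f(J)$. By the claim, $J_0$ has infinitely many translates in $J$, contrary to Lemma~\ref{Lines}.

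\medskip\noindent\textbf{5. Conclusion.}
We check \eqref{Chart}. Let $J=[ao,bo]$ and $J'=[a'o,b'o]$.

Suppose $a^{-1}b=a'^{-1}b'$. If this element is in $H$, then $F(a)^{-1}F(b)$ and $F(a')^{-1}F(b')$ both equal its image by $\phi$. Otherwise $J$ is a non periodic arc, so $a'a^{-1}\in L$ by (d), and we conclude by \eqref{Equiv}.

Suppose conversely that $F(a)^{-1}F(b)=F(a')^{-1}F(b')$. If $J$ is a point or a periodic arc, so is $J'$ by Step 4. Then $a^{-1}b$ and $a'^{-1}b'$ lie in $H$ and have the same image by $\phi$, so they are equal. Otherwise Step 4 gives $g\in L$ sending $J$ onto $J'$. The elements $\theta(g)$ and $F(a')F(a)^{-1}=F(b')F(b)^{-1}$ agree on the non periodic arc $f(J)$, so they are equal. As $F$ is injective, $a'=ga$ and $b'=gb$.

By (a) and Lemma~\ref{Build}, we get a geometric isomorphism $\hat\phi$ from $K$ onto $K'=\langle\Fac(Y')\rangle$. It agrees with $\phi$ on $H\cap\Fac(Y)$, and satisfies $\|\hat\phi(g)\|=\mu(g)$ on $\Fac(Y)$. Taking reduced products extends these facts to $H$ and to $K$ respectively. Finally, if $K\cap K'\ne N$, an arc of $Y'$ is a translate of an arc of $Y$. When $H=N$, approximating the endpoints as in Step 4 contradicts \eqref{T3}.
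\end{proof}

\section{Extending geometric isomorphisms}

\begin{lemma}\label{Dense}
Suppose $H$ is dense in $K$. Then every periodic arc of $Ko$ lies in an $H$-block, and $K$ is almost free over $H$ for any $\mu$ as in Section~\ref{RealSec}.
\end{lemma}

\begin{proof}
A periodic line $\ell$ which overlaps $Ko$ has an arc in an $H$-block. Sliding this arc along $\ell$ by $A_\ell$ shows that all of $\ell$ lies in that block.

Let $D\subset K$ be finite. Whenever $g,h,gh\in D$, the segments $I_g$, $gI_h$ and $I_{gh}$ are the sides of a tripod. Identify the two copies of each non degenerate leg. This defines a system of isometries on the disjoint union of the $I_g$, $g\in D$, whose generators are restrictions of elements of $K$. Apply Theorem~\ref{Imanishi}.

We claim that the closure of an interval $J$ of minimal type lies in an $H$-block. By density some subinterval of $J$ does. By minimality every point of $J$ has a neighbourhood which does. Call an end of $J$ bad if no arc of $\bar J$ starting at this end lies in a block. A generator defined on the germ of $J$ at a bad end sends it to the germ at a bad end of an interval of minimal type. So for small $t$, the points at distance $t$ from the bad ends form a finite invariant set. By minimality this set is empty, which proves the claim.

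Each $I_g$ is thus cut into finitely many closed intervals. Call such an interval \emph{free} if it does not lie in an $H$-block. Free intervals are of finite type, and the generators send them onto free intervals. For each orbit of free intervals under the generators, choose $e_i\in K$ such that they are translates of $I_{e_i}$, and set $\pi(t_i)=e_i$. A free interval $J$ is not periodic, so $J=x_JI_{e_i}$ for a unique $x_J\in B$. By uniqueness, if a generator induced by $u\in K$ sends $J$ to $J'$, then $x_{J'}=ux_J$.

Going along $I_g$, list $1$, then the elements $x_J$ and $x_Je_i$ over the ends of the free intervals, then $g$. This writes $g$ as a reduced product $h_0e_{i_1}^{\pm1}h_1\cdots e_{i_m}^{\pm1}h_m$ with $h_j\in H$. Set $w_g=h_0t_{i_1}^{\pm1}h_1\cdots t_{i_m}^{\pm1}h_m$. The length condition holds with $\epsilon=0$, and $w_g=g$ if $g\in H$.

Finally let $g,h,gh\in D$. The centre of their tripod is not interior to a free interval of any side, since a generator would then be defined on only part of that interval. So we can cut $w_g$, $w_h$ and $w_{gh}$ at an element lying over the centre. The two words read along each leg agree, by the compatibility of the $x_J$. Hence $w_gw_h=w_{gh}$.
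\end{proof}

\begin{proof}[Proof of Proposition~\ref{Extension}]
Consider the subarcs of $I_y$ which have endpoints at rational distances from $o$ and lie in an $H^\perp$-block. Let $Z\le H^\perp$ be the span of the corresponding factors; it is countably spanned. As $H^\perp=H'^\perp$, Lemma~\ref{Build} extends $\phi$ by the identity on $Z$ to a geometric isomorphism
$$\phi_1:H_1=\langle H,Z\rangle\to H_1'=\langle H',Z\rangle,$$
and $H_1^\perp=H_1'^\perp$. Every arc of $I_y$ overlaps an $H$-block or a $Z$-block. So $H_1$ is dense in the span $K$ of $H_1$ and $y$.

We now define $d_\mu$. If $J$ is an interval contained in an $H_1$-block, let $|J|$ be its length. Let $|J|'$ be the supremum of $\|\phi_1(a^{-1}b)\|$ over the segments $[ao,bo]\subset J$. Set
$$d_\mu(u,v)=d(u,v)+\sum_J\big(|J|'-|J|\big),$$
where $J$ runs over the non degenerate intersections of $[u,v]$ with $H_1$-blocks. Since $\phi_1$ is bi-Lipschitz, the sum converges absolutely and $d_\mu$ is bi-Lipschitz to $d$. It is $B$-invariant. Since $\phi_1$ preserves reduced products, it is additive along segments, and $\mu(h)=\|\phi_1(h)\|$ on $H_1$.

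Lemma~\ref{Dense} and Proposition~\ref{Real} give an extension $\hat\phi:K\to K'$. It preserves factors, so $K'$ is countably spanned and $H_1'$ is dense in $K'$. Thus $K'^\perp=H_1'^\perp=H_1^\perp=K^\perp$.

Under the additional hypothesis, $\phi_1$ lengthens no factor of $y$, because a factor lying in $H_1$ is a reduced product of factors lying in $H$ or $Z$. So $d_\mu\le d$ on every subsegment of $I_y$, with strict inequality on one of them. Hence $\|\hat\phi(y)\|=\mu(y)<\|y\|$.
\end{proof}

\section{Contracting a convex subgroup}\label{ContrSec}

We treat in turn the three cases of Proposition~\ref{Contraction}. Except in Lemma~\ref{LineCase}, we assume that $G$ is not cyclic.

\subsection{The case of a periodic line}

\begin{lemma}\label{LineCase}
If $\ell$ is a periodic line through $o$, then $\langle\Fac(\ell)\rangle$ has a geometric automorphism which halves norms.
\end{lemma}

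\begin{proof}
Write $A=A_\ell=E(c)\cap B$ with $E(c)=\{c^m:m\in\Z^\U\}$, and view $A$ as a subgroup of $\Z^\U$. Let $A_0=A\cap N$. Since $\lambda/\tau(c)$ is infinite, $A_0$ contains $\nu!$ for some infinite $\nu$. Euclidean division by $\nu!$ shows that $A=A_0+W$, where $W=\bigcap_{k\ge1}kA$. Both $W$ and $W\cap A_0$ are rational vector spaces. So $A=A_0\oplus V$ for a rational vector space $V$.

Let $\theta$ be the identity on $A_0$ and multiplication by $1/2$ on $V$. Let $f$ be the homothety of $\ell$ with centre $o$ and ratio $1/2$. The group $A$ is abelian, transitive on $\ell$ and full on $\ell$. Lemma~\ref{Full} applies, with $c_x\in A$.
\end{proof}

\subsection{The free case}

\begin{lemma}\label{FreeCase}
Let $K$ be a countably spanned convex subgroup. Suppose $Ko$ contains no periodic arc and $K$ has no subgroup of surface type. Then there is a geometric isomorphism $K\to K'$ which halves norms, with $K\cap K'=N$.
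\end{lemma}

\begin{proof}
By Proposition~\ref{Real}, it is enough to show that $K$ is almost free over $N$ for $\mu=\frac12\|\cdot\|$. Let $D\subset K$ be finite. We may assume that $D$ is not contained in $N$, and that it contains a non trivial element $n$ of $N$. Arc stabilizers in $Ko$ are trivial, so $o$ is the only fixed point of $n$ in $Ko$. Therefore $L=\langle D\rangle$ has no fixed point in $Ko$, and its minimal subtree $Y$ contains $o$.

Let $L=L_1*\dots*L_k*\mathbb F$ be a Grushko decomposition relative to $\langle D\cap N\rangle\le L_1$. By Theorem~\ref{Rips}, each $L_i$ fixes a point of $Y$. Take trees $Y_j$ as in Theorem~\ref{Horbez}, and let $v_j$ be the vertex of $Y_j$ fixed by $L_1$. It is sent to $o$. The distance from $v_j$ to $gv_j$ is half the translation length of $n\cdot gng^{-1}$, and the same formula holds for $o$ in $Y$. So we can fix $j$ such that $d(v_j,gv_j)\le\|g\|+\epsilon$ for all $g\in D$. Let $f:Y_j\to Y$ be the Lipschitz map.

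Choose representatives $v$ of the orbits of vertices, including $v_j$, and elements $a_v\in K$ over $f(v)$, with $a_{v_j}=1$. In the $i$-th orbit of edges choose an edge from $v$ to $x_iv'$, where $v,v'$ are representatives and $x_i\in L$. Set $\pi(t_i)=a_v^{-1}x_ia_{v'}$. Its norm is at most the length of this edge.

Edge groups are trivial. So Bass--Serre theory embeds $L$, as the group of loops at $v_j$, in the free product of the vertex groups $L_v$ with $\mathbb F(t_1,t_2,\dots)$. The substitution $t_i\mapsto x_i$ sends each loop back to the element it represents. Map this free product to $N*\mathbb F(t_1,t_2,\dots)$ by sending $s\in L_v$ to $a_v^{-1}sa_v$, and let $w_g$ be the image of $g\in L$.

The map $g\mapsto w_g$ is a morphism, and $w_g=g$ on $D\cap N$. The conjugating elements cancel along a loop, so $\pi(w_g)=g$. The letters $t_i^{\pm1}$ of $w_g$ correspond to the edges of $[v_j,gv_j]$, which gives the length condition.
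\end{proof}

\subsection{The case of a surface}

We use two facts about a compact surface group $S$, for which see \cite[Section 3]{Per}; for closed surfaces they are classical. First, $S$ is freely indecomposable relative to its boundary subgroups. Second, a non cyclic finitely generated subgroup of infinite index in $S$ splits freely relative to the boundary elements it contains. The next lemma is close in spirit to Reynolds's theorem on indecomposable trees \cite{Rey}.

\begin{lemma}\label{Maximal}
Let $S$ be of surface type, and suppose $gY_S$ overlaps $Y_S$. Then $L=\langle S,g\rangle$ is of surface type and contains $S$ with finite index. Consequently, $S$ lies in a subgroup of surface type which has the same tree and is full on it.
\end{lemma}

\begin{proof}
The set $LY_S$ is a subtree. It is the minimal subtree of $L$, and contains no periodic arc.

Suppose that $L$ splits freely relative to the boundary subgroups of $S$. Then $S$ fixes a vertex of the Bass--Serre tree, and $g$ does not fix this vertex. So $S$ and $S'=gSg^{-1}$ generate their free product. Let $I$ be an arc of $Y_S\cap gY_S$. Cover $I$ by finitely many $S$-translates of each of three disjoint subarcs. This gives a finite set $\Sigma\subset S\setminus\{1\}$ such that every point of $I$ is sent into $I$ by at least two elements of $\Sigma$. Choose $\Sigma'\subset S'\setminus\{1\}$ in the same way.

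Since $L$ is countable and arc stabilizers are trivial, some $x\in I$ has trivial stabilizer in $L$. Apply to $x$ elements of $\Sigma$ and $\Sigma'$ alternately, staying in $I$ at each step. After $m$ steps we reach at least $2^m$ distinct points. But in a coordinate on $I$, each step has the form $t\mapsto\pm t+c$, with $c$ in a fixed finite set. So the number of points reached is polynomial in $m$, a contradiction.

Theorem~\ref{Rips} now applies to $L$. By indecomposability, $Y_S$ lies in a single member of the covering family. This member overlaps its translates by $S$ and by $g$, so $L$ preserves it. Thus $L$ is of surface type. The boundary elements of $S$ are elliptic, so they are boundary elements of $L$. By the two facts above, $S$ has finite index in $L$. In particular $Y_L=Y_S$.

A proper extension of this kind decreases the absolute value of the Euler characteristic. After finitely many of them we reach a full subgroup.
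\end{proof}

Call a convex subgroup $K\neq N$ \emph{minimal} if every convex subgroup which meets it in more than $N$ contains it. By indecomposability, $\langle\Fac(Y_S)\rangle$ is minimal whenever $S$ is of surface type. In particular it is spanned by one element.

\begin{lemma}\label{SurfaceCase}
Let $S$ be of surface type and full on $Y=Y_S$, with $o\in Y$. For every $r>0$ there is a geometric isomorphism $\phi_r$ from $\langle\Fac(Y)\rangle$ onto a minimal convex subgroup $K_r$, which multiplies norms by $r$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_m$ generate representatives of the conjugacy classes of boundary subgroups. The fixed point $u_i$ of $b_i$ in $Y$ is the midpoint of $I_{b_i}$. We look for a morphism $\theta:S\to B$ and elements $c_i\in B$ such that:
\begin{enumerate}
\item $\|\theta(s)\|=r\|s\|$ for all $s\in S$;
\item $\theta(b_i)=c_ib_ic_i^{-1}$, and $c_iu_i$ is the midpoint of $I_{\theta(b_i)}$;
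\item if $s$ is hyperbolic and is not a $k$-th power in $S$, then $\theta(s)$ is not a $k$-th power in $M$.
\end{enumerate}
Take $\sigma_j$ as in Theorem~\ref{Orbit}. For irreducible minimal actions on real trees, convergence of translation lengths implies equivariant Gromov convergence \cite{Pau}. So there are $a_j\in\wt Y$ such that the morphisms $\theta_j(s)=a_j^{-1}\sigma_j(s)a_j$ satisfy $\|\theta_j(s)\|\to r\|s\|$ for all $s$.

Each $\theta_j$ satisfies condition 2. Indeed, write $\sigma_j(b_i)=tb_it^{-1}$ with $t\in S$. Then $tu_i$ is the only fixed point of $\sigma_j(b_i)$ in $Y$, so $c_i=a_j^{-1}t$ works. Each $\theta_j$ also satisfies condition 3. Indeed, $\sigma_j(s)$ is hyperbolic, so any of its roots preserves its axis by Lemma~\ref{Lines}, and lies in $S$ by fullness. Saturation now gives $\theta$ and the $c_i$.

By condition 1, the map $so\mapsto\theta(s)o$ extends to an equivariant homothety $f$ of ratio $r$ from $Y$ onto a subtree $Y'$. As $S$ acts faithfully on $Y$, the morphism $\theta$ is injective, and $S'=\theta(S)$ is of surface type with tree $Y'$.

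We claim that $S'$ is full on $Y'$. If not, Lemma~\ref{Maximal} gives a group of surface type which contains $S'$ properly, with finite index. This group is generated by its hyperbolic elements, so one of them, say $g$, is not in $S'$. Write $g^k=\theta(s)$ with $k\geq1$. Then $s$ is hyperbolic, so $s=t^k$ for some $t\in S$ by condition 3. By uniqueness of roots $g=\theta(t)$, a contradiction.

By condition 2 we have $f(u_i)=c_iu_i$. So the last hypothesis of Lemma~\ref{Full} holds on the orbits of the points $u_i$. It holds at all other points of $Y$, since their stabilizers in $S$ are trivial and $B$ is transitive. Lemma~\ref{Full} gives $\phi_r$, with $K_r=\langle\Fac(Y')\rangle$.
\end{proof}

\subsection{Proof of Proposition~\ref{Contraction}}

Let $K_y$ be the span of $y$. Any convex subgroup of $K_y$ other than $N$ contains a factor of $y$ of positive norm. It is therefore enough to find a countably spanned convex subgroup $K$ with $N\ne K\le K_y$, and a geometric isomorphism $\alpha:K\to K'$ which multiplies norms by some $r<1$, such that
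$$K'=K\qquad\text{or}\qquad K'\cap K_y=N.$$
In the first case take $H=K$ and $\phi=\alpha$. In the second, take $H=\langle K,K'\rangle$, and use Lemma~\ref{Build} to define $\phi$ as $\alpha$ on $K$ and $\alpha^{-1}$ on $K'$. A factor of $y$ lying in $H$ is a reduced product of factors of $y$ lying in $K$ or $K'$. Those lying in $K'$ are in $N$. So the factor lies in $K$, and $\phi$ multiplies its norm by $r$.

Suppose first that $K_yo$ contains a periodic arc. Then it contains the whole periodic line $\ell$, which we may translate so that it passes through $o$. The group $\langle\Fac(\ell)\rangle$ is spanned by one element, and we conclude by Lemma~\ref{LineCase}.

If there is no periodic arc and $K_y$ has no subgroup of surface type, we conclude by Lemma~\ref{FreeCase} with $K=K_y$.

In the remaining case $K_y$ contains a subgroup $S$ of surface type, and $Y_S\subset K_yo$. By Lemma~\ref{Maximal} and after conjugating in $K_y$, we may assume that $S$ is full on $Y_S$ and that $o\in Y_S$. Consider the maps $\phi_r$ of Lemma~\ref{SurfaceCase} for $0<r<1$. If $K_r\cap K_y=N$ for some $r$, take $\alpha=\phi_r$.

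Otherwise, by minimality, every $K_r$ lies in $K_y$. So each $K_r$ contains the factors given by some subarc of $I_y$ with endpoints at rational distances from $o$. There are only countably many such subarcs, so the same one occurs for two values $r<r'$. By minimality $K_r=K_{r'}$. We take $K=K_r$ and $\alpha=\phi_r\circ\phi_{r'}^{-1}$, which multiplies norms by $r/r'<1$. \qed

\end{document}
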